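\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\OL}{\mathcal{O}_L}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}(\Qpbar/\Qp)}
\newcommand{\tree}{\mathcal{T}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem*{maintheo}{Theorem}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\title[Crystalline representations of $\GL_2(\Qp)$ and the tree]
{Crystalline representations of $\GL_2(\Qp)$ and bounded eigenfunctions
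on the tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F, 22E50}

\begin{document}

\begin{abstract}
Berger and Breuil used $(\varphi,\Gamma)$-modules to show that the unitary
Banach representation of $\GL_2(\Qp)$ attached to an irreducible
two-dimensional crystalline representation of $\Gal$ is nonzero,
topologically irreducible and admissible. We give a short proof of this
theorem which takes place entirely on the Bruhat--Tits tree. Non-vanishing
comes from the self-adjointness of the Hecke operator. The other two
properties come from Cramer's rule, applied to a three-term recurrence.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and notation}

\subsection{Introduction}

Let $p$ be a prime and let $V$ be an absolutely irreducible crystalline
representation of $\Gal$ of dimension $2$. Its Hodge--Tate weights determine
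an algebraic representation of $\GL_2(\Qp)$, and the eigenvalues of its
Frobenius determine an unramified principal series. Completing the tensor
product of these two representations with respect to a finitely generated
invariant $\OL$-submodule which spans it gives a unitary Banach
representation $\Pi(V)$ (see \S\ref{defpi}). Nothing in this definition
prevents the submodule from being the whole space, in which case $\Pi(V)$
would be zero.

Breuil conjectured that $\Pi(V)$ is nonzero, topologically irreducible and
admissible, and obtained the first cases, in small weight, by computing on
the tree modulo $p$ (\cite{Bre03}, \cite{Bre04}). For $\varphi$-semisimple
$V$, the conjecture is the main theorem of Berger and Breuil in \cite{BB04}
(see also \cite{BB10} and \cite{Col10}). Following an idea of Colmez
\cite{Col04}, they identify the dual of $\Pi(V)$ with a space of
$\psi$-compatible sequences in the $(\varphi,\Gamma)$-module of $V$. This
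requires Wach modules and their comparison with $D_{\rm cris}(V)$, Colmez's
theory of $D^\sharp$, a model of $\Pi(V)$ made of functions of class
$\mathcal{C}^r$, and a study of the intertwining operator. Pa\v{s}k\=unas
\cite{Pas09} treated the non-semisimple case for $p>2$, using their theorem
and Colmez's work on the $p$-adic Langlands correspondence. Direct
constructions of invariant norms are given in \cite{Vig08}, \cite{DI12},
\cite{AKS13} and \cite{Ass17}. They apply to $\GL_2$ of other $p$-adic fields
as well, but only for restricted values of the parameters.

In this article we show that a direct argument gives all three properties, in
every weight. The representation $\Pi(V)$ is the completed cokernel of an
operator $T-a$ on a space of finitely supported functions on the tree, where
$T$ is the Hecke operator and $|a|<1$. We make two observations.

The first is that $T$ is self-adjoint, so that the dual of $\Pi(V)$ is the
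kernel of the \emph{same} operator $T-a$ on bounded functions. If $\Pi(V)$
were zero, $T-a$ would therefore have a \emph{unique} bounded Green function.
Uniqueness forces this function to be scalar and radial, and a scalar
recurrence shows that no such function exists (\S\ref{nonzero}).

The second is that a bounded eigenfunction, restricted to a half-tree, is a
sequence of polynomials with integral coefficients which satisfies three-term
congruences. The Wronskian of two such sequences is divisible by a product of
cyclotomic polynomials, and this product accounts for all of its decay at the
origin. After dividing by it, one can pass to the limit in Cramer's rule. It
follows that, up to a fixed polynomial factor, every eigenfunction is an
$\OL[[X]]$-linear combination of two given ones on the half-tree
(Proposition \ref{key}). Irreducibility and admissibility are quick
consequences (\S\ref{results}). We obtain:

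\begin{maintheo}
For every absolutely irreducible crystalline representation $V$ of $\Gal$ of
dimension $2$, the representation $\Pi(V)$ is nonzero, topologically
irreducible and admissible.
\end{maintheo}

There is no condition on $p$, and the semisimplicity of $\varphi$ plays no
role. Apart from elementary facts about the tree and about symmetric powers,
we use only the Hahn--Banach theorem, the Weierstrass preparation theorem and
the noetherianity of Iwasawa algebras. We do not recover the finer results of
\cite{BB04} on the restriction of $\Pi(V)$ to the Borel subgroup, such as its
description in terms of the $(\varphi,\Gamma)$-module of $V$.

Several ingredients have a history. The presentation by $T-a$ is that of
\cite{Bre03}. The scalar recurrence is a special case of the computation of
Banach--Hecke algebras by Schneider and Teitelbaum \cite{ST06}. Our
polynomials are additive analogues of the Mazur--Tate elements, whose
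three-term relations are classical (see \cite{MTT86}, and \cite{Spr17} for
their matrix form). The Wronskian is a finite-level counterpart of the
determinant $(\log(1+X)/X)^{k-1}$ of a Wach module in $D_{\rm cris}(V)$
(\cite{Ber04}). Finally, the restriction to a half-tree plays the part of
Colmez's $D^\sharp$, and the idea of deducing admissibility from finiteness
on two halves is taken from \cite[\S5.4]{BB04}.

\subsection{Notation}\label{nota}

Coefficients lie in a finite extension $L$ of $\Qp$, with ring of integers
$\OL$. We normalise $\val(p)=1$ and $|x|=p^{-\val(x)}$. We write
$G=\GL_2(\Qp)$, $K=\GL_2(\Zp)$, $K_n=1+p^n\mathrm{M}_2(\Zp)$ for $n\geq1$, and
$B$ for the upper triangular subgroup of $G$. We set
\[
u^b=\begin{pmatrix}1&b\\0&1\end{pmatrix}\ \ (b\in\Qp),\qquad u=u^1,\qquad
s=\begin{pmatrix}p&0\\0&1\end{pmatrix},\qquad\text{so that } su=u^ps.
\]

We fix an integer $k\geq2$ and put $r=k-2$ and $h=k-1$. Let $(e_1,e_2)$ be the
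standard basis of $L^2$ and let $W=\Sym^rL^2$, a space of dimension $h$. We
give $W$ the $K$-invariant norm $\|\cdot\|$ for which the monomials
$e_1^ie_2^{r-i}$ are orthonormal. The following facts are standard.
\begin{itemize}
\item[(W1)] $W$ is absolutely irreducible under every open subgroup of $G$
(such a subgroup is Zariski dense).
\item[(W2)] For $b\neq0$, the operator $u^b-1$ is nilpotent on $W$, with
kernel $Le_1^r$ and cyclic vector $e_2^r$.
\item[(W3)] $W$ has a nondegenerate bilinear form such that
$\langle gw,gw'\rangle=\det(g)^r\langle w,w'\rangle$ for $g\in G$.
\end{itemize}

A unitary Banach representation of $G$ is \emph{admissible} if its continuous
dual is finitely generated over $L\otimes_{\OL}\OL[[K]]$ (\cite[\S3]{ST02}).
If $J$ is a compact open subgroup of $G$, the ring $\OL[[J]]$ is noetherian
(\cite[V.2.2.4]{Laz65}). We use the Hahn--Banach theorem in the following
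form: a proper closed subspace of an $L$-Banach space is annihilated by a
nonzero continuous linear form, and continuous linear forms separate points
(\cite[\S9]{Sch02}).

\section{Crystalline representations of $\GL_2(\Qp)$}

This part recalls what $\Pi(V)$ is and describes its dual as a space of
functions on the tree.

\subsection{Definition of $\Pi(V)$}\label{defpi}

We first record the definition given in \cite[\S1.1]{BB04}, with the
normalisations of \cite[\S4.3]{BB04}.

Twisting $V$ by a power of the cyclotomic character twists $\Pi(V)$ by a
unitary character. We may therefore assume that the Hodge--Tate weights of $V$
are $0$ and $k-1$, with $k\geq2$. Let $\alpha^{-1}$ and $\beta^{-1}$ be the
eigenvalues of $\varphi$ on $D_{\rm cris}(V)$; as in \cite{BB04}, the field
$L$ is taken to contain them. Since $V$ is absolutely irreducible, they can be
ordered so that
\begin{equation}\label{slopes}
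0<\val(\beta)\leq\val(\alpha),\qquad \val(\alpha)+\val(\beta)=k-1.
\end{equation}
This is all that we shall use about $V$. Let $I$ be the space of locally
constant functions $F:G\to L$ such that
\[
F\left(\smat{x}{*}{0}{y}g\right)=\alpha^{-\val(x)}(p/\beta)^{\val(y)}F(g),
\]
with $G$ acting by right translation, and let $\pi=W\otimes_LI$.

\begin{defi}
Let $\Theta$ be a finitely generated $\OL[G]$-submodule of $\pi$ which spans
$\pi$ over $L$. We set $\Pi(V)=L\otimes_{\OL}\varprojlim_n\Theta/p^n\Theta$.
\end{defi}

Any two such $\Theta$ are commensurable, so the choice does not matter. The
definition includes the case $\alpha=p\beta$, in which $I$ is reducible. From
now on we put
\[
a=\alpha+\beta,\qquad\delta=\alpha\beta/p,\qquad\text{so that }\ |a|<1\
\text{ and }\ |\delta|=p^{-r}.
\]

\subsection{Another description of $\Pi(V)$}\label{tree}

Here we write $\pi$ as the cokernel of $T-a$. This is well known
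(\cite{Bre03}), and we include a proof to fix the normalisations.

The vertices of the tree $\tree$ are the homothety classes of $\Zp$-lattices
$\Lambda\subset\Qp^2$. We write $\Lambda'\prec\Lambda$ if $\Lambda'$ is a
sublattice of index $p$ in $\Lambda$. These pairs give the edges of $\tree$,
and $G$ permutes them transitively. Let $\Lambda_0=\Zp^2$. Each vertex has a
unique representative of the form
\[
\Lambda_{n,b}=u^bs^n\Lambda_0\qquad(n\in\mathbb{Z},\ b\in\Qp/p^n\Zp).
\]
The sublattices of index $p$ in $\Lambda_{n,b}$ are the $\Lambda_{n+1,b+ip^n}$
for $0\leq i<p$, and $p\Lambda_{n-1,b}$.

For $\Lambda=g\Lambda_0$ and $w\in W$, put $\|w\|_\Lambda=\|g^{-1}w\|$. We
have $\|w\|_{p\Lambda}=p^r\|w\|_\Lambda$, and
$\|w\|_\Lambda\leq\|w\|_{\Lambda'}$ if $\Lambda'\subset\Lambda$. Moreover
\begin{equation}\label{highest}
\|e_1^r\|_{\Lambda_{n,b}}=p^{nr}=|\delta|^{-n}.
\end{equation}

Let $E$ be the space of functions $f$ from the set of lattices to $W$ such
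that $f(p\Lambda)=\delta f(\Lambda)$. The number $\|f(\Lambda)\|_\Lambda$
depends only on the vertex defined by $\Lambda$, and we let $\|f\|$ be its
supremum. Let $E_{\rm b}$ be the Banach space of those $f$ with
$\|f\|<\infty$, let $E_{\rm c}$ be the subspace of those supported on finitely
many vertices, and let $E_{\rm c}^0$ be the unit ball of $E_{\rm c}$. The
formulas
\[
(gf)(\Lambda)=g\cdot f(g^{-1}\Lambda),\qquad
(Tf)(\Lambda)=\sum_{\Lambda'\prec\Lambda}f(\Lambda')
\]
define an isometric action of $G$ and an operator $T$ which commutes with it
and satisfies $\|Tf\|\leq\|f\|$. In coordinates,
\begin{equation}\label{hecke}
(Tf)(\Lambda_{n,b})=\sum_{i=0}^{p-1}f(\Lambda_{n+1,b+ip^n})
+\delta f(\Lambda_{n-1,b}).
\end{equation}

\begin{prop}\label{presentation}
There is a $G$-equivariant isomorphism $E_{\rm c}/(T-a)E_{\rm c}\simeq\pi$.
\end{prop}

\begin{proof}
We have $E_{\rm c}=W\otimes_LC$, where $C$ is the space of $L$-valued
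functions $\phi$, supported on finitely many vertices, such that
$\phi(p\Lambda)=\delta\phi(\Lambda)$. As $T$ acts through $C$, it is enough to
show that $C/(T-a)C\simeq I$.

Let $[\Lambda]\in C$ be the function supported on the class of $\Lambda$ with
value $1$ at $\Lambda$, and let $F_0\in I$ be the $K$-invariant function with
$F_0(1)=1$. The scalar matrix $p^{-1}$ acts by $\delta$ on both $C$ and $I$,
so $[g\Lambda_0]\mapsto gF_0$ defines a $G$-equivariant map $\rho:C\to I$. The
image of
\[
T[\Lambda_0]=[s^{-1}\Lambda_0]+\sum_{i=0}^{p-1}[p^{-1}u^is\Lambda_0]
\]
is $K$-invariant and takes the value $\alpha+p\cdot\beta/p=a$ at $1$. Hence it
equals $aF_0$, and $\rho$ vanishes on $(T-a)C$.

Let $C_n\subset C$ be the subspace of functions supported within distance $n$
of $\Lambda_0$. For $n\geq1$ we have $\rho(C_n)\subset I^{K_n}$, and we claim
that equality holds. For $g\in K$, the value $F_0(gs^{-1})$ is $\alpha$ if the
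lower left entry of $g$ is divisible by $p$, and $\beta/p$ otherwise. Since
$\alpha\neq\beta/p$ by \eqref{slopes}, the function
$\Phi=s^{-1}F_0-(\beta/p)F_0$ has support $BK_1$. Thus
$s^{1-n}\Phi\in\rho(C_n)$ has support $BK_1s^{n-1}=BK_n$. Its translates under
$K$ span $I^{K_n}$, because $K$ is transitive on
$B\backslash G/K_n=\mathbb{P}^1(\mathbb{Z}/p^n\mathbb{Z})$. This proves the
claim.

Finally, $T-a$ is injective on $C$: look just beyond a vertex of the support
which is farthest from $\Lambda_0$. Therefore
\[
\dim C_n/(T-a)C_{n-1}=\dim C_n-\dim C_{n-1}=(p+1)p^{n-1}=\dim I^{K_n}.
\]
So $\rho$ induces $C_n/(T-a)C_{n-1}\simeq I^{K_n}$ for all $n\geq1$, and we
take the direct limit.
\end{proof}

The $\OL[G]$-module $E_{\rm c}^0$ is generated by the $h$ functions
$e_1^ie_2^{r-i}\otimes[\Lambda_0]$. We take $\Theta$ to be its image in $\pi$.

\subsection{The dual of $\Pi(V)$}\label{dual}

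We now identify $\Pi(V)^*$ with a space of eigenfunctions of $T$.

\begin{defi}
We set $H=\{f\in E_{\rm b}\mid Tf=af\}$ and $M=\{f\in H\mid\|f\|\leq1\}$.
\end{defi}

Both are stable under $G$. We give $M$ the topology of pointwise convergence.
It is closed in a product of lattices of $W$, hence compact, and the action of
$K$ makes it a topological $\OL[[K]]$-module. Let $\eta:G\to\OL^\times$ be the
character $g\mapsto\det(g)^r\delta^{-\val(\det g)}$.

\begin{prop}\label{duality}
There is a $G$-equivariant isomorphism of Banach spaces
$\Pi(V)^*\simeq H\otimes\eta^{-1}$, under which the weak topology induces on
$M$ the topology of pointwise convergence.
\end{prop}

\begin{proof}
Put $\nu(g\Lambda_0)=\val(\det g)$. For $f\in E_{\rm c}$ and $f'\in E$, set
\[
(f,f')=\sum_\Lambda\delta^{-\nu(\Lambda)}\langle f(\Lambda),f'(\Lambda)\rangle.
\]
The sum is over lattices up to homothety, which makes sense because
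$\nu(p\Lambda)=\nu(\Lambda)+2$. By (W3) we have $(gf,gf')=\eta(g)(f,f')$, and
the term indexed by $\Lambda=g\Lambda_0$ is
$\eta(g)\langle g^{-1}f(\Lambda),g^{-1}f'(\Lambda)\rangle$. As $\eta(g)$ is a
unit, the pairing identifies $E_{\rm b}$ with the continuous dual of
$E_{\rm c}$, up to equivalence of norms.

The relation $\Lambda'\prec\Lambda$ is equivalent to $p\Lambda\prec\Lambda'$
and implies $\nu(\Lambda')=\nu(\Lambda)+1$. Summing over pairs up to
homothety, we get
\[
(Tf,f')=\sum_{\Lambda'\prec\Lambda}\delta^{-\nu(\Lambda)}
\langle f(\Lambda'),f'(\Lambda)\rangle
=\sum_{p\Lambda\prec\Lambda'}\delta^{-\nu(\Lambda')}
\langle f(\Lambda'),f'(p\Lambda)\rangle=(f,Tf').
\]
By Proposition \ref{presentation}, $\Pi(V)^*$ is the space of continuous
linear forms on $E_{\rm c}$ which vanish on $(T-a)E_{\rm c}$, and this space
is therefore $H$. The last assertion holds because $M$ is bounded and
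$E_{\rm c}$ has dense image in $\Pi(V)$.
\end{proof}

\section{Bounded eigenfunctions and power series}

In this part we study the restrictions of the elements of $H$ to one half of
the tree. The outcome is Proposition \ref{key}.

Let $\Lambda_0'=ps^{-1}\Lambda_0$, so that $\Lambda_0'\prec\Lambda_0$, and let
$J$ be the open subgroup of $K$ which stabilises $\Lambda_0'$. Removing the
edge between $\Lambda_0$ and $\Lambda_0'$ cuts $\tree$ into two $J$-stable
halves. We call $\tree^+$ the half containing $\Lambda_0$, and $\tree^-$ the
other one. The vertices of $\tree^+$ are the $\Lambda_{n,b}$ with $n\geq0$ and
$b\in\Zp$. Since $s\Lambda_{n,b}=\Lambda_{n+1,pb}$, we have
\begin{equation}\label{exhaust}
\tree^+\subset s^{-1}\tree^+\subset s^{-2}\tree^+\subset\cdots,\qquad
\bigcup_{n\geq0}s^{-n}\tree^+=\tree.
\end{equation}

\subsection{Two lemmas}

We isolate here the only two places where the inequality $|a|<1$ is used.

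\begin{lemm}\label{recurrence}
Let $(c_n)_{n\geq m}$ be a sequence in $L$ such that $(\delta^{-n}c_n)_n$ is
bounded and $pc_{n+1}-ac_n+\delta c_{n-1}=0$ for all $n>m$. Then $c_n=0$ for
all $n\geq m$.
\end{lemm}

\begin{proof}
The sequence $y_n=\delta^{-n}c_n$ satisfies $y_{n-1}=ay_n-p\delta y_{n+1}$ for
$n>m$. Hence $\sup|y_n|\leq\max(|a|,|p\delta|)\sup|y_n|$, and
$\max(|a|,|p\delta|)<1$.
\end{proof}

\begin{lemm}\label{edge}
If $H'$ is a nonzero $G$-stable subspace of $H$, then the map
$H'\to W\oplus W$ given by $f\mapsto(f(\Lambda_0),f(\Lambda_0'))$ is
surjective.
\end{lemm}

\begin{proof}
The image $Y$ is stable under $J$. Its first projection is nonzero, because
$G$ is transitive on lattices, so it is $W$ by (W1). Suppose that
$Y\neq W\oplus W$. By (W1) again, $Y$ is then the graph of a scalar
$\lambda\in L$. Translating by $G$, we find that
$f(\Lambda')=\lambda f(\Lambda)$ for all $f\in H'$ and all
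$\Lambda'\prec\Lambda$. The chain $p\Lambda\prec\Lambda'\prec\Lambda$ gives
$\lambda^2=\delta$, and $Tf=af$ gives $(p+1)\lambda=a$. Thus $0<|\lambda|<1$.
Choose $f\in H'$ with $f(\Lambda_0)=e_1^r$. For $n\geq0$ we have
$f(\Lambda_{n,0})=\lambda^ne_1^r$, whose norm at $\Lambda_{n,0}$ is
$|\lambda|^{-n}$ by \eqref{highest}. This contradicts the boundedness of $f$.
\end{proof}

\subsection{From the tree to $\OL[[X]]$}\label{poly}

We now encode the restriction of an eigenfunction to $\tree^+$ by a sequence
of polynomials.

Let $X=u-1$ and let $A=\OL[[X]]\subset\OL[[J]]$ be the Iwasawa algebra of
$u^{\Zp}$. It is compact and metrisable for the $(p,X)$-adic topology. We
write $f^+$ for the restriction of $f$ to $\tree^+$, and
$M^+=\{f^+\mid f\in M\}$. This is a quotient of the $\OL[[J]]$-module $M$. Put
\[
\omega_n=(1+X)^{p^n}-1\quad(n\geq0),\qquad
q_n=\omega_n/\omega_{n-1}\quad(n\geq1).
\]
These polynomials are monic, and $q_n$ is prime to $\omega_{n-1}$ in $L[X]$.

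For $n\geq0$, let $E_n$ be the space of functions $\phi:\Zp/p^n\Zp\to W$,
viewed as an $L[X]$-module by $(u\phi)(b)=u\cdot\phi(b-1)$. To $f\in E$ we
attach $f_n\in E_n$, given by $f_n(b)=f(\Lambda_{n,b})$. The map
$f\mapsto f_n$ is $L[X]$-linear, and $f^+$ amounts to the sequence
$(f_n)_{n\geq0}$.

By (W2), we can fix a multiple $e$ of $e_2^r$ such that $\OL[u]e$ contains the
unit ball of $W$. Let $\epsilon_n\in E_n$ be the function with value $e$ at
$0$ and $0$ elsewhere.

\begin{lemm}\label{cyclic}
The map $P\mapsto P\epsilon_n$ induces an isomorphism
$L[X]/(\omega_n^h)\simeq E_n$. If $f\in M$, then $f_n\in\OL[X]\epsilon_n$.
\end{lemm}

\begin{proof}
Let $0\leq b<p^n$. Since $se=e$ and $s^nu=u^{p^n}s^n$, the unit ball of
$\|\cdot\|_{\Lambda_{n,b}}$ is contained in
$u^bs^n\OL[u]e=u^b\OL[u^{p^n}]e$. For any polynomial $P$, the function
$u^bP(u^{p^n})\epsilon_n$ is supported at $b$, with value $u^bP(u^{p^n})e$.
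Summing over $b$ gives the second assertion, and shows that $\epsilon_n$
generates $E_n$ over $L[X]$. The element $u^{p^n}$ acts on $E_n$ through its
action on values, so $\omega_n^h$ kills $E_n$ by (W2). We conclude by noting
that $\dim E_n=hp^n=\deg\omega_n^h$.
\end{proof}

For each $f\in M$ and $n\geq0$, we choose $\theta_n=\theta_n(f)\in\OL[X]$ such
that $f_n=\theta_n\epsilon_n$.

\begin{lemm}\label{threeterm}
Let $f\in M$.
\begin{itemize}
\item[(i)] We have $\theta_0e=f(\Lambda_0)$ and
$\theta_1e=af(\Lambda_0)-f(\Lambda_0')$ in $W$.
\item[(ii)] For $n\geq1$, we have in $L[X]$
\[
\theta_{n+1}\equiv a\theta_n\pmod{q_n^h},\qquad
\theta_{n+1}\equiv a\theta_n-p\delta\theta_{n-1}\pmod{\omega_{n-1}^h}.
\]
\item[(iii)] If $f_n=0$ and $f_{n+1}=0$, then $f_j=0$ for $0\leq j\leq n$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $\tr:E_{n+1}\to E_n$ be summation over the fibres, and let
$\iota:E_n\to E_{n+1}$ be the pull-back. These maps are $L[X]$-linear, $\iota$
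is injective, $\tr\circ\,\iota=p$ and $\tr\epsilon_{n+1}=\epsilon_n$. The
equation $Tf=af$ at $\Lambda_0$ reads $\tr f_1=af(\Lambda_0)-f(\Lambda_0')$,
whence (i). For $n\geq1$, formula \eqref{hecke} gives
$\tr f_{n+1}-af_n=-\delta\,\iota f_{n-1}$, whence (iii). We can rewrite the
last equation as
\[
(\theta_{n+1}-a\theta_n)\epsilon_n=-\delta\,\iota(\theta_{n-1}\epsilon_{n-1}).
\]
The right-hand side is killed by $\omega_{n-1}^h$. By Lemma \ref{cyclic},
$\omega_n^h$ therefore divides $\omega_{n-1}^h(\theta_{n+1}-a\theta_n)$, which
is the first congruence. Applying $\tr$ to both sides gives the second.
\end{proof}

\begin{lemm}\label{torsionfree}
Every nonzero polynomial $P\in\OL[X]$ acts injectively on $M^+$.
\end{lemm}

\begin{proof}
Suppose first that $P=\omega_m$, and let $f\in M$ satisfy $u^{p^m}f^+=f^+$.
For $n\geq m$, the values of $f_n$ are fixed by $u^{p^n}$, so
$f_n(b)=c_n(b)e_1^r$ with $c_n(b)\in L$, by (W2). Invariance under $u^{p^m}$
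then says that $c_n(b)$ depends only on $b$ modulo $p^m$. By \eqref{highest}
and \eqref{hecke}, Lemma \ref{recurrence} applies to $(c_n(b))_{n\geq m}$ for
each $b\in\Zp$. Hence $f_n=0$ for $n\geq m$, and $f^+=0$ by Lemma
\ref{threeterm}(iii).

In general, $P$ has finitely many roots, so there is an $m$ such that
$\gcd(P,\omega_n^h)$ divides $\omega_m^h$ in $L[X]$ for every $n$. If
$Pf^+=0$, then each $f_n$ is killed by $P$ and by $\omega_n^h$, hence by
$\omega_m^h$. Thus $\omega_m^hf^+=0$, and $f^+=0$ by the first case.
\end{proof}

\subsection{A Wronskian}\label{wronskian}

We come to the main step, which shows that two suitable eigenfunctions control
all the others on $\tree^+$. For $f,f'\in M$ and $n\geq0$, set
\[
D_n(f,f')=\theta_n(f)\theta_{n+1}(f')-\theta_{n+1}(f)\theta_n(f')\in\OL[X].
\]

\begin{lemm}\label{divisible}
We have $D_n(f,f')=(\omega_n/X)^h\Delta_n(f,f')$ with
$\Delta_n(f,f')\in\OL[X]$, and $|\Delta_n(f,f')(0)|=|D_0(f,f')(0)|$ for all
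$n\geq0$.
\end{lemm}

\begin{proof}
For $n\geq1$, Lemma \ref{threeterm}(ii) gives
\[
D_n\equiv0\pmod{q_n^h},\qquad D_n\equiv p\delta D_{n-1}\pmod{\omega_{n-1}^h}.
\]
By induction, $D_n$ is divisible in $L[X]$ by
$(q_1\cdots q_n)^h=(\omega_n/X)^h$. This polynomial is monic with integral
coefficients, so the quotient lies in $\OL[X]$. The second congruence also
gives $D_n(0)=(p\delta)^nD_0(0)$. The value of $(\omega_n/X)^h$ at $0$ is
$p^{nh}$, and $p\delta/p^h$ is a unit.
\end{proof}

\begin{prop}\label{key}
Let $H'$ be a nonzero $G$-stable subspace of $H$. There exist
$f',f''\in H'\cap M$ and a nonzero polynomial $\Delta\in\OL[X]$, all of whose
roots $x\in\Qpbar$ satisfy $0<|x|<1$, such that
\[
\Delta\cdot M^+\subset A\cdot(f')^++A\cdot(f'')^+.
\]
\end{prop}

\begin{proof}
By Lemma \ref{edge}, for $N$ large there are $f',f''\in H'\cap M$ whose values
at $(\Lambda_0,\Lambda_0')$ are $(p^Ne,0)$ and $(0,p^Ne)$ respectively. The
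annihilator of $e$ in $L[X]$ is $(X^h)$, so Lemma \ref{threeterm}(i) gives
$D_0(f',f'')(0)=-p^{2N}$. As $A$ is compact, there is an infinite set
$S\subset\mathbb{N}$ along which $\Delta_n(f',f'')$ converges to some
$\Delta\in A$. By Lemma \ref{divisible}, $\Delta(0)\neq0$.

Let $f\in M$. Any three vectors $v,v',v''\in\OL[X]^2$ satisfy Cramer's
identity
\[
\det(v',v'')\,v+\det(v'',v)\,v'+\det(v,v')\,v''=0.
\]
Apply it to the vectors $(\theta_n,\theta_{n+1})$ attached to $f$, $f'$ and
$f''$, and divide by $(\omega_n/X)^h$. We find that the element
\[
f^{(n)}=\Delta_n(f',f'')\,f+\Delta_n(f'',f)\,f'+\Delta_n(f,f')\,f''
\]
of $M$ has zero image in $E_n$ and in $E_{n+1}$. By Lemma
\ref{threeterm}(iii), it has zero image in $E_j$ for $0\leq j\leq n$. Now let
$n$ tend to infinity in a subset of $S$ along which $\Delta_n(f'',f)$ and
$\Delta_n(f,f')$ converge in $A$, say to $\lambda'$ and $\lambda''$. Then
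$f^{(n)}$ converges pointwise to $\Delta f+\lambda'f'+\lambda''f''$, which
therefore vanishes on $\tree^+$.

This proves the inclusion for the power series $\Delta$, which does not depend
on $f$. By Weierstrass preparation, we can multiply $\Delta$ by a unit of $A$
so that it becomes a scalar multiple of a distinguished polynomial. Its roots
then satisfy $|x|<1$, and they are nonzero because $\Delta(0)\neq0$.
\end{proof}

\begin{coro}\label{finite}
The $A$-module $M^+$ is finitely generated.
\end{coro}

\begin{proof}
We may assume that $H\neq0$ and apply Proposition \ref{key} with $H'=H$. By
Lemma \ref{torsionfree}, multiplication by $\Delta$ embeds $M^+$ in a module
with two generators over the noetherian ring $A$.
\end{proof}

\section{Properties of $\Pi(V)$}

This last part establishes the three assertions of the theorem in turn.

\subsection{Non-vanishing}\label{nonzero}

The argument of this paragraph uses nothing from the previous part except
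Lemma \ref{recurrence}.

\begin{theo}\label{notzero}
We have $\Pi(V)\neq0$.
\end{theo}

\begin{proof}
Suppose that $\Pi(V)=0$. Then $\Theta=p\Theta$, so each of the finitely many
generators of the $\OL[G]$-module $E_{\rm c}^0$ lies in
$pE_{\rm c}^0+(T-a)E_{\rm c}$. Hence there is an integer $N$ such that
\[
E_{\rm c}^0\subset pE_{\rm c}^0+(T-a)\,p^{-N}E_{\rm c}^0.
\]
By iterating, we can write any element of $E_{\rm c}^0$ as
$(T-a)\sum_{n\geq0}p^{n-N}\phi_n$ with $\phi_n\in E_{\rm c}^0$, the series
converging in $E_{\rm b}$. On the other hand, $H=0$ by Proposition
\ref{duality}, which means that $T-a$ is injective on $E_{\rm b}$. So for each
$w\in W$ there is a \emph{unique} $\gamma_w\in E_{\rm b}$ such that
\begin{equation}\label{green}
(T-a)\gamma_w=w\otimes[\Lambda_0].
\end{equation}

By uniqueness, $w\mapsto\gamma_w$ is linear and $K$-equivariant. The
endomorphisms $c(\Lambda):w\mapsto\gamma_w(\Lambda)$ of $W$ therefore satisfy
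$c(g\Lambda)=g\,c(\Lambda)\,g^{-1}$ for $g\in K$. The stabiliser of $\Lambda$
in $K$ is open, so (W1) shows that $c(\Lambda)$ is a scalar. It then depends
only on the $K$-orbit of $\Lambda$. For $n\geq0$, let $c_n$ be the common
value of the $c(\Lambda_{n,b})$ with $b\in\Zp$.

As $\gamma_{e_1^r}$ is bounded, \eqref{highest} shows that
$(\delta^{-n}c_n)_n$ is bounded. Evaluating \eqref{green} at $\Lambda_{n,0}$
for $n\geq1$ gives $pc_{n+1}-ac_n+\delta c_{n-1}=0$. By Lemma
\ref{recurrence}, all the $c_n$ are zero. But the $p+1$ lattices
$\Lambda'\prec\Lambda_0$ form a single $K$-orbit, so evaluating \eqref{green}
at $\Lambda_0$ gives $(p+1)c_1-ac_0=1$. This is a contradiction.
\end{proof}

\begin{rema}
This proof is not specific to $\Qp$. Let $F$ be a finite extension of $\Qp$,
with uniformiser $\varpi$ and residue field of order $q$, whose conjugates lie
in $L$. Take $W=\bigotimes_{\sigma:F\to L}(\Sym^{r_\sigma}L^2)^\sigma$, and
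suppose that $|\delta|=|\varpi|^{\sum r_\sigma}$ and $|a|<1$. In the
definitions of $E$ and $T$, and in the proofs of Proposition \ref{duality},
Lemma \ref{recurrence} and Theorem \ref{notzero}, replace $p$ by $\varpi$
where it acts on lattices and by $q$ where it counts them. Replace also
$e_1^r$ by $\bigotimes_\sigma e_1^{r_\sigma}$ and $\det^r$ by
$\prod_\sigma(\sigma\circ\det)^{r_\sigma}$. The same argument shows that the
representation $E_{\rm c}/(T-a)E_{\rm c}$ of $\GL_2(F)$ has a nonzero
completion, with no condition on the $r_\sigma$.
\end{rema}

\subsection{Irreducibility and admissibility}\label{results}

It remains to draw the consequences of Proposition \ref{key}.

\begin{theo}\label{irreducible}
The only closed $G$-stable subspaces of $\Pi(V)$ are $0$ and $\Pi(V)$.
\end{theo}

\begin{proof}
Let $\Pi'\neq\Pi(V)$ be a closed $G$-stable subspace, and let $H'\subset H$ be
its annihilator (Proposition \ref{duality}). By Hahn--Banach, $H'$ is nonzero,
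and it is enough to show that $H'=H$. The module $M'=H'\cap M$ is $G$-stable
and closed in $M$, hence an $A$-submodule. Let $(M')^+$ be its image in $M^+$,
and consider the ideal
\[
\mathfrak{a}=\{P\in L[u]\mid p^NP(u)\,M^+\subset(M')^+\text{ for }N\gg0\}
\]
of $L[u]=L[X]$. By Proposition \ref{key} it is nonzero, and its monic
generator has the form $P_0=\prod_i(u-z_i)$ with $z_i\in\Qpbar$ and
$0<|z_i-1|<1$.

We claim that $P(u^p)\in\mathfrak{a}$ implies $P(u)\in\mathfrak{a}$. Indeed,
for $N$ large and every $f\in M$, the function
$s\,p^NP(u)f=p^NP(u^p)\,sf$ agrees on $\tree^+$ with an element of $M'$. So
$p^NP(u)f$ agrees with an element of $M'$ on $s^{-1}\tree^+$, which contains
$\tree^+$.

Apply the claim to $P_1=\prod_i(u-z_i^p)\in L[u]$. Since $P_0$ divides
$P_1(u^p)$, we get $P_1\in\mathfrak{a}$, and so $P_1=P_0$ by comparing
degrees. But $|z^p-1|<|z-1|$ whenever $0<|z-1|<1$, so a root of $P_0$ farthest
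from $1$ could not be a root of $P_1$. Hence $P_0=1$, that is,
$p^NM^+\subset(M')^+$ for some $N$.

Let $f\in M$. For every $n\geq0$, the function $p^Ns^nf$ agrees on $\tree^+$
with an element of $M'$. Thus $p^Nf$ agrees on $s^{-n}\tree^+$ with an element
of $M'$. By \eqref{exhaust}, $p^Nf$ is a pointwise limit of elements of $M'$,
so it lies in $M'$. Therefore $H'=H$.
\end{proof}

\begin{theo}\label{admissible}
The dual $\Pi(V)^*$ is finitely generated over $L\otimes_{\OL}\OL[[K]]$. In
other words, $\Pi(V)$ is admissible.
\end{theo}

\begin{proof}
Let $M^-$ be the module of restrictions of elements of $M$ to $\tree^-$. We
have an $\OL[[J]]$-linear injection $M\hookrightarrow M^+\oplus M^-$. By
Corollary \ref{finite}, $M^+$ is finitely generated over $\OL[[J]]$. The
matrix $\smat{0}{1}{p}{0}$ sends $\Lambda_0$ to $\Lambda_0'$ and $\Lambda_0'$
to $p\Lambda_0$. It therefore normalises $J$ and exchanges $\tree^+$ and
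$\tree^-$. As it preserves $M$, the module $M^-$ is finitely generated over
$\OL[[J]]$ too. This ring is noetherian, so $M$ is finitely generated over
$\OL[[J]]$, and hence over $\OL[[K]]$. Twisting by the unitary character
$\eta^{-1}$ preserves finite generation, and Proposition \ref{duality}
concludes the proof.
\end{proof}

Theorems \ref{notzero}, \ref{irreducible} and \ref{admissible} together are
the theorem of the introduction.

\end{document}
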